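\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}

\title{Periodic flats in coarse median spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

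\begin{abstract}
We prove a flat torus theorem for all quasigeodesic coarse median spaces of finite rank. A virtually abelian group of automorphisms coarsely preserves a quasimedian copy of $(\R^k,\ell^\infty)$ if and only if it satisfies a simple semisimplicity condition, and the quality of this flat depends only on the parameters of the space. The action need not be proper and the group need not be finitely generated. This extends and sharpens the theorem of Azuelos and Hagen for hierarchically hyperbolic spaces. The semisimplicity condition is automatic inside a group acting properly and coboundedly. In such a group, virtually abelian subgroups satisfy the ascending chain condition, and the highest ones are quasiconvex and hyperoctahedral. As a first step, we show that every such space is equivariantly quasi-isometric to a Helly graph.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

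By the Flat Torus Theorem, a virtually $\Z^n$ group acting properly by semisimple isometries on a CAT(0) space acts cocompactly on a convex Euclidean subspace \cite[II.7]{BH}. In a CAT(0) cube complex one would like the invariant subspace to respect the median too. Haglund achieved this for cyclic groups \cite{Hag}, and Woodhouse found an invariant product of quasilines for virtually $\Z^n$ groups \cite{Woo}. The product may need more than $n$ factors, as for the $(3,3,3)$ triangle group acting on $\R^3$. Wise and Woodhouse showed that highest abelian subgroups of cocompactly cubulated groups act cocompactly on convex subcomplexes \cite{WW}.

Azuelos and Hagen recently obtained a coarse version for hierarchically hyperbolic spaces (HHSs) \cite[Thms.~1.3 and 6.1]{AH}. They show that a virtually $\Z^n$ group acting properly and hierarchically semisimply preserves an $n$--dimensional quasiflat, any two points of which are joined by a hierarchy path staying near it. The constants do not depend on the group. Their proof uses the hierarchy throughout. The conclusion, however, concerns only the metric and the coarse median, since hierarchy paths are the quasimedian quasigeodesics.

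We prove that a coarse median of finite rank, in the sense of Bowditch \cite{Bow13}, is enough. The class of such spaces contains all HHSs and all finite-dimensional CAT(0) cube complexes. Definitions are recalled in Section~\ref{sec:background}; our coarse median spaces are always quasigeodesic, and an \emph{automorphism} is an isometry that coarsely preserves the coarse median $\mu$. The following replaces hierarchical semisimplicity.

\begin{defn}\label{defn:balanced}
Let $G$ act by automorphisms on a coarse median space $(X,d,\mu)$. A subset $S\subseteq G$ is \emph{balanced} if
\[
\sup_{g\in S}d\big(x,\mu(g^{-1}x,x,gx)\big)<\infty
\]
for some, equivalently every, $x\in X$. An element $g$ is \emph{median-semisimple} if $\langle g\rangle$ is balanced.
\end{defn}

In a hyperbolic space, this singles out the elliptic and loxodromic isometries. Write $\ell^\infty_k$ for $\R^k$ with the supremum norm and the coordinatewise median. A map $\phi$ is \emph{$C$--equivariant} if $d(g\phi(v),\phi(gv))\le C$ for all $g,v$. Here is a short form of our main result, Theorem~\ref{thm:main}.

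\begin{thm}\label{thm:intro}
Let $X$ be a coarse median space of rank at most $\nu$. There is a constant $C$, depending only on the parameters of $X$, such that the following are equivalent for every virtually abelian group $A$ acting on $X$ by automorphisms.
\begin{enumerate}
\item\label{it:bal} $A$ has a balanced abelian subgroup of finite index.
\item\label{it:flat} There are $k\le\nu$, an isometric action of $A$ on $\ell^\infty_k$, and a $C$--equivariant, $C$--quasimedian $(C,C)$--quasi-isometric embedding $\phi\colon\ell^\infty_k\to X$.
\end{enumerate}
If $A$ is finitely generated, they are also equivalent to:
\begin{enumerate}\setcounter{enumi}{2}
\item\label{it:elements} Every element of $A$ is median-semisimple.
\end{enumerate}
In \eqref{it:flat}, $A$ acts cocompactly on an invariant affine subspace $F$, and $\phi$ sends the segments of $F$ to quasimedian quasigeodesics of uniform quality. If $A$ is virtually $\Z^n$ and acts properly on $X$, then $\dim F=n$.
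\end{thm}

Finite generation is needed for \eqref{it:elements}, because $\bigoplus_{\mathbb N}\Z/2$ acts on a tree with unbounded orbits. Theorem~\ref{thm:intro} contains \cite[Thm.~1.3]{AH}, as explained in Remark~\ref{rem:HHS}, and goes further even when $X$ is an HHS. It drops properness and finite generation, and its hypothesis is necessary as well as sufficient. It also places the quasiflat inside a coarse median subalgebra that is itself a quasiflat of uniform quality; the corresponding product of quasilines in \cite[Prop.~3.2]{AH} has quality depending on $A$. Theorem~\ref{thm:main} moreover describes the coarse minset as a product, and removes the multiplicative error after an invariant change of metric.

Call an action \emph{geometric} if it is cobounded and metrically proper. For geometric actions the hypothesis of Theorem~\ref{thm:intro} comes for free. For hierarchically hyperbolic groups, the analogous fact is \cite[Thm.~3.1]{DHS}.

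\begin{thm}\label{thm:semisimple}
If $G$ acts geometrically by automorphisms on a coarse median space of finite rank, then every element of $G$ is median-semisimple.
\end{thm}

A virtually $\Z^n$ subgroup of $G$ is \emph{highest} if none of its finite-index subgroups lies in a copy of $\Z^{n+1}$ in $G$. It is \emph{hyperoctahedral} if its point group is conjugate in $GL_n(\R)$ to a group of signed permutation matrices.

\begin{cor}\label{cor:groups}
Let $G$ be as in Theorem~\ref{thm:semisimple}.
\begin{enumerate}
\item\label{it:acc} Virtually abelian subgroups of $G$ are finitely generated and satisfy the ascending chain condition. Theorem~\ref{thm:intro} gives each of them an invariant flat.
\item\label{it:highest} Highest virtually abelian subgroups of $G$ have quasiconvex orbits and are hyperoctahedral.
\end{enumerate}
\end{cor}

For hierarchically hyperbolic groups this is in \cite[Sec.~7]{AH}, and the cubical case of \eqref{it:highest} goes back to \cite{WW}. Cashen, Chu and Tao recently used hyperoctahedrality to decide which virtually abelian groups and which Coxeter groups carry a coarsely equivariant coarse median \cite{CCT}. In finite rank, Corollary~\ref{cor:groups} extends that obstruction to arbitrary groups.

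The proofs take place in the following model. Below, \emph{uniform} means depending only on the parameters of $X$.

\begin{thm}\label{thm:model}
Let $G$ act by automorphisms on a coarse median space $X$ of finite rank. Then $X$ is contained in the vertex set of a Helly graph $(M,\sigma)$, not necessarily locally finite, which carries a median algebra operation $\med$, and:
\begin{enumerate}
\item the inclusion $X\to M$ is a quasimedian quasi-isometry with uniform constants;
\item the action of $G$ extends to $M$, preserving $\sigma$ and $\med$ exactly;
\item\label{it:lip} $\sigma(\med(p_1,p_2,p_3),\med(q_1,q_2,q_3))\le\max_i\sigma(p_i,q_i)$.
\end{enumerate}
\end{thm}

In particular, $X$ is equivariantly quasi-isometric to a coarsely injective space. Haettel, Hoda and Petyt proved this for HHSs \cite{HHP}. Petyt and Zalloum proved it for \emph{strong} coarse median spaces, where hulls of finite sets are assumed to be quasi-isometric to cube complexes \cite{PZ}. We use their method of building a space from walls and chains; the new point is that no assumption on hulls is needed.

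We do not extend everything in \cite{AH}. We give no analogue of item (5) of their Theorem~6.1, or of their result on central extensions. Nor do we address quasiflat closing, which in our setting includes the flat closing problem for cocompactly cubulated groups.

\subsection{Sketch of the proof}
We treat \emph{every} subset of $X$ as a halfspace, but measure distance only by chains of subsets that are nested with room to spare. Arguments with ultralimits show that the resulting dual space $M$ is quasi-isometric to $X$. After that, finite rank is used through a single fact: long chains cannot cross pairwise in large numbers.

The subsets that some element of $A$ skewers fall into at most $\nu$ pairs of opposite classes, and each pair provides one coordinate of the flat. Each class has an optimal speed, and we find an equivariant height function that realises it. Cutting the classes at prescribed heights gives points of $M$. Heights of optimal speed are what make the constants independent of $A$. Semisimplicity is needed to show that these points are at finite distance from $X$ and that the remaining factor has bounded orbits.

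This scheme is modelled on cubical arguments: skewering and essential cores come from \cite{CS} (see also \cite{Fio}), and the ordering of classes of hyperplanes from \cite{WW,Woo}.

\subsection{Outline of the paper}
Section~\ref{sec:background} collects background, and Section~\ref{sec:model} proves Theorem~\ref{thm:model}. Section~\ref{sec:skewered} studies skewered sets. The flat torus theorem is proved in Section~\ref{sec:main}. Theorem~\ref{thm:semisimple} and Corollary~\ref{cor:groups} are proved in Section~\ref{sec:applications}.

\section{Background on coarse median spaces}\label{sec:background}

\subsection{Median algebras}
In a median algebra, the \emph{interval} $[a,b]$ is the set of points $\med(a,b,z)$. A subset is \emph{convex} if it contains the interval between any two of its points. A \emph{wall} is a partition into two nonempty convex sets, and two walls \emph{cross} if each side of one meets each side of the other. We use the following facts \cite{Bow13,BowMA}.
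\begin{itemize}
\item[(M1)] Finitely many pairwise intersecting convex sets have a common point.
\item[(M2)] Disjoint nonempty convex sets are separated by a wall. The rank is the largest number of pairwise crossing walls.
\item[(M3)] In rank at most $\nu$, the convex hull of $S$ is obtained by applying $S\mapsto\bigcup_{a,b\in S}[a,b]$ a total of $\nu$ times.
\end{itemize}
If $Q$ is a nonempty closed convex subset of a complete median metric space $(Z,\rho)$, then each $x\in Z$ has a \emph{gate} $x_Q\in Q$, which satisfies $\rho(x,z)=\rho(x,x_Q)+\rho(x_Q,z)$ for all $z\in Q$ \cite{CDH}.

\subsection{Coarse medians}
A map between metric spaces with ternary operations is \emph{$K$--quasimedian} if it commutes with the operations up to an error of at most $K$.

\begin{defn}
A \emph{coarse median space of rank at most $\nu$} is a quasigeodesic space $(X,d)$ with a map $\mu\colon X^3\to X$ and a function $\kappa\ge1$ such that:
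\begin{itemize}
\item[(C1)] $d(\mu(x,y,z),\mu(x',y',z'))\le\kappa(0)\big(d(x,x')+d(y,y')+d(z,z')+1\big)$;
\item[(C2)] for each $S\subseteq X$ with $|S|\le n$, there are a finite median algebra $\Pi$ of rank at most $\nu$, a $\kappa(n)$--quasimedian map $f\colon\Pi\to X$, and a map $\bar f\colon S\to\Pi$ with $d(s,f\bar f(s))\le\kappa(n)$ for all $s\in S$.
\end{itemize}
The \emph{parameters} are $\nu$, $\kappa$ and the quasigeodesic constant. A group acts \emph{by automorphisms} if it acts by $\kappa(0)$--quasimedian isometries.
\end{defn}

We take $\nu\ge1$. Replacing $d$ by the path metric of a Rips graph and perturbing $\mu$ changes the parameters only uniformly. So we assume that $X$ is the vertex set of a connected graph, that $\mu$ is symmetric, and that $\mu(x,x,y)=x$. By (C1) and (C2), an identity valid in all median algebras holds in $X$ up to an error depending only on the identity and the parameters.

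Put $[a,b]=\{\mu(a,b,z):z\in X\}$. A set $Q$ is \emph{$K$--quasiconvex} if $[a,b]$ lies in the $K$--neighbourhood of $Q$ for all $a,b\in Q$.

\subsection{Ultralimits}
The next statement is due to Bowditch \cite[Sec.~9]{Bow13}, \cite[Thm.~6.9]{Bow18}; see also \cite{Zei}.

\begin{thm}\label{thm:cone}
Let $(X_j,d_j)$ be based coarse median spaces with common parameters, and let $r_j\to\infty$. An ultralimit $(Z,d)$ of the spaces $(X_j,d_j/r_j)$ is a complete geodesic space, and the limit of the coarse medians makes it a median algebra of rank at most $\nu$. This median is induced by a median metric $\rho$ that is bilipschitz to $d$.
\end{thm}

\section{A Helly model}\label{sec:model}

This section proves Theorem~\ref{thm:model}. Fix $X$ of rank at most $\nu$, and a group $G$ acting on it by automorphisms.

\subsection{A coarse Helly property}

\begin{prop}\label{prop:helly}
For each $K$ there is $K'$, depending only on $K$ and the parameters, with the following property. Let $\mathcal Q$ be a family of pairwise intersecting $K$--quasiconvex sets with $\sup_{Q\in\mathcal Q}d(x,Q)<\infty$ for some $x$. Then some point of $X$ is $K'$--close to every member of $\mathcal Q$.
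\end{prop}

\begin{proof}
Otherwise there are such families $\mathcal Q_j$, in spaces $X_j$ with common parameters, for which $r_j=\min_y\sup_{Q\in\mathcal Q_j}d(y,Q)$ tends to infinity. Let $x_j$ attain the minimum, and form the ultralimit $Z$ based at $x=\lim x_j$.

Each sequence $Q_j\in\mathcal Q_j$ has as its limit a closed convex set $Q\subseteq Z$ with $d(x,Q)\le1$. Any two of these limits intersect. Indeed, take $a_j\in Q_j$ and $b_j\in Q'_j$ within $r_j$ of $x_j$, and $z_j\in Q_j\cap Q'_j$. Then $\mu(a_j,b_j,z_j)$ is $K$--close to both sets and $O(r_j)$--close to $x_j$.

For a finite collection $\mathcal P$ of the limit sets, (M1) lets us define $x_{\mathcal P}$ as the gate of $x$ in $\bigcap\mathcal P$. The convex hull of $\{x_Q:Q\in\mathcal P\}$ meets $\bigcap\mathcal P$, again by (M1), and by (M3) it lies in a ball about $x$ whose radius is independent of $\mathcal P$. Hence $\rho(x,x_{\mathcal P})$ is bounded. For $\mathcal P\subseteq\mathcal P'$ we have $\rho(x,x_{\mathcal P'})=\rho(x,x_{\mathcal P})+\rho(x_{\mathcal P},x_{\mathcal P'})$, so the net $(x_{\mathcal P})$ is Cauchy. Its limit $y=\lim y_j$ lies in every limit set. But we can choose $Q_j\in\mathcal Q_j$ with $d(y_j,Q_j)\ge r_j$, a contradiction.
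\end{proof}

\subsection{Chains}
Let $I(a,b)$ be the $1$--neighbourhood of $\bigcup_{g\in G}g[g^{-1}a,g^{-1}b]$. It is uniformly Hausdorff close to $[a,b]$. For $S\subseteq X$, put $J(S)=\bigcup_{a,b\in S}I(a,b)$. The operator $J$ commutes with $G$, and $J(S)$ contains the $1$--neighbourhood of $S$. The following observation is Bowditch's \cite{BowCH}.

\begin{lem}\label{lem:hull}
The sets $[a,b]$ and $J^\nu(S)$ are uniformly quasiconvex.
\end{lem}

\begin{proof}
For intervals, use the median identity expressing their convexity. A point of $J^\nu(S)$ is uniformly close to a $\nu$--fold iterated median, built from $2^\nu$ points of $S$ and boundedly many auxiliary points. Given $a,b\in J^\nu(S)$ and $z\in X$, apply (C2) to $z$ and all the points used to build $a$ and $b$. Then $\mu(a,b,z)$ is uniformly close to the image of a point in the convex hull of finitely many points $\bar f(s)$ with $s\in S$. By (M3), that image is uniformly close to $J^\nu(S)$.
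\end{proof}

From now on, $H$ and $K$, with or without indices, denote nonempty proper subsets of $X$, and $H^c=X\smallsetminus H$.

\begin{defn}
Write $K\Subset H$ if $J(K)\subseteq H$ and $J(H^c)\subseteq K^c$. A \emph{chain} of length $m$ is a sequence $\bH=(H_1\Supset\dots\Supset H_m)$. Its \emph{sides} are $\bH^-=H_1^c$ and $\bH^+=H_m$. Two chains \emph{cross} if each side of one meets each side of the other.
\end{defn}

The relation $\Subset$ is $G$--invariant and is reversed by taking complements. It persists if we shrink $K$ or enlarge $H$.

\begin{lem}\label{lem:rank}
There is a uniform $w$ such that no $\nu+1$ chains of length $w$ cross pairwise.
\end{lem}

\begin{proof}
Put $N=4\binom{\nu+1}2$, $e=\lceil\kappa(N)\rceil+1$ and $w=2(\nu+1)e+1$. Given pairwise crossing chains, choose a point in each of the $N$ intersections of sides, and apply (C2) to these points.

Consider one of the chains. Intervals of $\Pi$ with endpoints in $f^{-1}(H_i)$ lie in $f^{-1}(H_{i-e})$, and similarly for complements. The map $\bar f$ sends the chosen points of $\bH^+$ into $f^{-1}(H_{w-e})$, and those of $\bH^-$ into $f^{-1}(H_{1+e}^c)$. By (M3), these two sets have disjoint convex hulls, so a wall of $\Pi$ separates them. The $\nu+1$ walls obtained in this way cross pairwise, contradicting (M2).
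\end{proof}

\begin{prop}\label{prop:separation}
For each $m$ there is $R$, depending only on $m$ and the parameters, such that any two points at distance at least $R$ lie on opposite sides of a chain of length $m$.
\end{prop}

\begin{proof}
Otherwise, take counterexamples $x_j,y_j\in X_j$ with $r_j=d(x_j,y_j)\to\infty$. Their limits $x,y$ in the ultralimit $Z$ are distinct.

We claim that $[x,y]$ contains a nondegenerate interval $[a,b]$ that is linearly ordered. If not, every nondegenerate interval in $[x,y]$ contains a square. Take a square in $[x,y]$ with adjacent edges $e_0,e_0'$, then a square in the interval spanned by $e_0$ with adjacent edges $e_1,e_1'$, and so on. Walls separating the endpoints of $e_0',\dots,e_\nu'$ then cross pairwise, contradicting (M2).

The morphism $\med(a,b,\cdot)$ maps $[x,y]$ onto $[a,b]$, so after relabelling it sends $x$ to $a$ and $y$ to $b$. Put $\Lambda=\kappa(0)$. If $a\le u\le v$ in $[a,b]$, then $d(a,u)\le\Lambda d(a,v)$ by (C1). Choose $0<\epsilon_1<\dots<\epsilon_m<d(a,b)$ with $\epsilon_{i+1}>\Lambda\epsilon_i$. Write $a=\lim a_j$ and $b=\lim b_j$, and define
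\[
H_i^j=\{u\in X_j:d(a_j,\mu(a_j,b_j,u))>\epsilon_ir_j\}.
\]
For any sequence $u_j\in X_j$, let $\bar u=\lim\mu(a_j,b_j,u_j)\in[a,b]$. The maps $\mu(a_j,b_j,\cdot)$ are uniformly quasimedian, so $z_j\in I(u_j,v_j)$ implies $\bar z\in[\bar u,\bar v]$. Hence
\[
\Lambda^{-1}\min\{d(a,\bar u),d(a,\bar v)\}\le d(a,\bar z)\le\Lambda\max\{d(a,\bar u),d(a,\bar v)\}.
\]
It follows that $H^j_{i+1}\Subset H^j_i$ for almost all $j$. Also $x_j\notin H_1^j$ and $y_j\in H_m^j$ for almost all $j$, a contradiction.
\end{proof}

\subsection{Orientations}
The construction here follows \cite{PZ}. Let $\cH$ be a family of nonempty proper subsets of $X$ that is closed under complements. A subfamily is \emph{linked} if its members intersect pairwise. An \emph{orientation} of $\cH$ is a linked subfamily containing $H$ or $H^c$ for every $H\in\cH$. Orientations are closed upwards in $\cH$, and by Zorn's lemma every linked subfamily extends to one. A point $x\in X$ determines the orientation $\{H:x\in H\}$.

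Let $\med(p_1,p_2,p_3)$ consist of the sets lying in at least two of the $p_i$. This makes the set of orientations a median algebra. A chain $\bH$ \emph{separates} $p$ from $q$ if $\bH^-\in p$ and $\bH^+\in q$. Let $\sigma(p,q)\in\{0,1,\dots,\infty\}$ be the supremum of the lengths of such chains in $\cH$. This is an extended metric, and $\sigma\le d$ on $X$. It satisfies Theorem~\ref{thm:model}\eqref{it:lip}, because any two majorities among three indices overlap.

Let $M(\cH)$ be the set of orientations at finite distance from those given by points of $X$. When $\cH$ consists of all nonempty proper subsets, we write $M=M(\cH)$ and regard $X$ as a subset of $M$.

\begin{lem}\label{lem:hellygraph}
If $p_i\in M(\cH)$ and integers $r_i\ge0$ satisfy $\sigma(p_i,p_j)\le r_i+r_j$ for all $i,j$, then the balls $B(p_i,r_i)$ have a common point. Thus $M(\cH)$ is the vertex set of a Helly graph, with path metric $\sigma$.
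\end{lem}

\begin{proof}
Let $\mathcal B_i$ be the family of first terms of chains $\bH$ of length $r_i+1$ with $\bH^+\in p_i$. Then $\sigma(p_i,q)\le r_i$ exactly when $\mathcal B_i\subseteq q$, so it suffices to show that $\bigcup_i\mathcal B_i$ is linked. If $H_1\in\mathcal B_i$ and $K_1\in\mathcal B_j$ were disjoint, then
\[
K_{r_j+1}^c\Supset\dots\Supset K_2^c\Supset H_1\Supset\dots\Supset H_{r_i+1}
\]
would be a chain of length $r_i+r_j+1$ separating $p_j$ from $p_i$.
\end{proof}

The next lemma uses the standard halving argument; compare \cite[Prop.~1.2]{Lang}.

\begin{lem}\label{lem:fix}
Let $\Gamma\le G$ preserve $\cH$ and have bounded orbits in $Y=M(\cH)$. Put $Y^\Gamma=\{p:\diam\Gamma p\le1\}$. Then $Y^\Gamma$ is a median subalgebra, and each $p\in Y$ is within $2\diam\Gamma p$ of it. It is also coarsely injective: if the $p_i$ in Lemma~\ref{lem:hellygraph} lie in $Y^\Gamma$, then the balls $B(p_i,r_i+1)$ have a common point in $Y^\Gamma$.
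\end{lem}

\begin{proof}
The first claim follows from Theorem~\ref{thm:model}\eqref{it:lip}. Let $N$ be $Y$ or an invariant intersection of balls, and let $O\subseteq N$ be an invariant set of finite diameter $D\ge2$. Put $r=\lceil D/2\rceil\le 2D/3$. Let $O'$ be the set of points of $N$ within $r$ of all points of $O$. Let $O''$ be the set of points of $O'$ within $r$ of all points of $O'$. Both are nonempty by Lemma~\ref{lem:hellygraph}, and $O''$ is invariant of diameter at most $r$. Iterating, we reach a point of $N\cap Y^\Gamma$ within $2D$ of all points of $O$. Apply this with $N=Y$, and with $N=\bigcap_{i,g}B(gp_i,r_i+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
The group $G$ acts on $M$ preserving all the structure. If $H_1\Supset H_2$ and two of $x,y,z\in X$ lie in $H_2$, then $\mu(x,y,z)\in H_1$. So the inclusion is $1$--quasimedian.

We show that $X$ is uniformly dense in $M$. Fix $p\in M$ and $x\in X$. Let $\mathcal Q$ consist of the members of $p$ that are quasiconvex with the constant of Lemma~\ref{lem:hull}. Let $e$ be an integer that serves as $K'$ in Proposition~\ref{prop:helly} for this constant.

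First we bound $d(x,Q)$ for $Q\in\mathcal Q$. The set $Q$ and the intervals $[x,z]$, for $z\in Q$, intersect pairwise. So some point $y$ is $e$--close to all of them. Let $\bH$ be a chain of length $m>e+1$ separating $x$ from $y$. If some $z\in Q$ lay outside $H_{m-e-1}$, then $[x,z]$ would lie outside $H_{m-e}$, and $y$ outside $H_m$. Hence $Q\subseteq H_{m-e-1}$, so $H_{m-e-1}\in p$. This gives $\sigma(x,y)\le\sigma(x,p)+e+1$. By Proposition~\ref{prop:separation}, $d(x,Q)$ is bounded independently of $Q$.

Now Proposition~\ref{prop:helly} gives $y\in X$ that is $e$--close to every member of $\mathcal Q$. Suppose that a chain of length $m>\nu+e$ separates $y$ from $p$. Then $J^\nu(H_m)$ belongs to $\mathcal Q$ and lies in $H_{m-\nu}$. So $y\in H_{m-\nu-e}$, which is absurd. Thus $\sigma(y,p)\le\nu+e$.

Finally, given $x,y\in X$, replace the vertices of a geodesic of $M$ between them by nearby points of $X$. By Proposition~\ref{prop:separation}, consecutive points are uniformly $d$--close. So $d(x,y)$ is at most a uniform multiple of $\sigma(x,y)$.
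\end{proof}

\section{Skewered sets and heights}\label{sec:skewered}

Let $A\le G$ be virtually abelian, let $B\unlhd A$ be an abelian subgroup of finite index, and fix $x\in X$. In this section we construct the coordinates of the flat. We do not assume semisimplicity yet. Constants denoted by $D$ need not be uniform.

\subsection{Directions and classes}
An element $a$ \emph{skewers} $H$ if $aH\Subset H$. In that case, define
\[
\Psi\colon M\to\Z,\qquad\Psi(p)=\max\{j:a^jH\in p\}.
\]
This is finite, because $p$ is at finite distance from points of $H$ and of $H^c$. It is $1$--Lipschitz, and $\Psi(ap)=\Psi(p)+1$. Write $\osc f=\sup f-\inf f$.

\begin{lem}\label{lem:qm}
Let $a$ skewer $H$, and let $Z\le G$ centralise $a$. The elements $z\in Z$ with $\osc(\Psi\circ z-\Psi)<\infty$ form a subgroup $Z'$ of index at most $\nu$, and $\osc(\Psi\circ z-\Psi)$ is bounded on $Z'$. In particular, $z\mapsto\Psi(zx)$ is a quasimorphism on $Z'$.
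\end{lem}

\begin{proof}
The formula $\osc(\Psi\circ z-\Psi\circ z')$ defines a right-invariant extended pseudometric on $Z$. Put $N=\nu(\nu+1)$. It suffices to show that no $\nu+1$ elements $z_0,\dots,z_\nu$ are pairwise more than $N(w+1)$ apart.

Suppose they are, and write $\Psi_i=\Psi\circ z_i$. For each pair $i,j$, choose two points at which the values of $\Psi_i-\Psi_j$ differ by more than $N(w+1)$. Let $s_i$ be the average of $\Psi_i$ over all $N$ chosen points. For each $i\ne j$, one of the points then satisfies $\Psi_i-\Psi_j\ge s_i-s_j+w+1$. Translating it by a power of $a$, we obtain a point where $\Psi_j=\lfloor s_j\rfloor$ and $\Psi_i\ge s_i+w$.

Let $\bH_i$ be the chain of sets $z_i^{-1}a^lH$ with $\lfloor s_i\rfloor<l\le\lfloor s_i\rfloor+w$. We have shown that $\bH_i^+$ meets $\bH_j^-$ whenever $i\ne j$. For large $l$, the point $a^lx$ lies on all the positive sides and $a^{-l}x$ on all the negative sides. This contradicts Lemma~\ref{lem:rank}.
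\end{proof}

Call $H$ \emph{skewered} if some $a\in B$ skewers it, and let $\cK$ be the family of skewered sets. It is $A$--invariant and closed under complements. For $H\in\cK$, fix such an $a$, and let $B_H$ be the subgroup given by Lemma~\ref{lem:qm} with $Z=B$. It contains $B_1=\{b^{\nu!}:b\in B\}$. A quasimorphism on an abelian group is at bounded distance from a homomorphism. So there is $\lambda\in\Hom(B,\R)$, with $\lambda(a)=1$, such that $\Psi(bp)-\Psi(p)-\lambda(b)$ is bounded over all $b\in B_H$ and $p\in M$. For $b\in B_H$, this gives:
\begin{itemize}
\item[(D1)] $bH\Subset H$ whenever $\lambda(b)$ is large enough.
\item[(D2)] For fixed $p\in M$, we have $H\in bp$ when $\lambda(b)$ is large enough, and $H\notin bp$ when $-\lambda(b)$ is large enough.
\end{itemize}
Two linearly independent homomorphisms map $B_1$ onto a coarsely dense subset of $\R^2$. Hence (D2) determines $\lambda$ up to a positive scalar; we call this ray the \emph{direction} of $H$. Nested skewered sets have the same direction, and $H^c$ has the opposite direction.

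For $H,K\in\cK$, write $H\preceq K$ if $bK\subseteq H$ for some $b\in B_1$. This is a preorder, and its equivalence classes form a poset $\cI$. Taking complements gives an order-reversing involution $\alpha\mapsto\bar\alpha$ of $\cI$ without fixed points. Each class contains arbitrarily long chains, and comparable classes have the same direction. For $b\in B_1$, (D1) gives:
\begin{itemize}
\item[(D3)] If $H\preceq K$, then $bK\Subset H$ whenever $\lambda(b)$ is large enough.
\end{itemize}
Consequently, any set lying between two members of a class is skewered and belongs to that class.

\begin{lem}\label{lem:classes}
We have $|\cI|=2k$ with $k\le\nu$.
\end{lem}

\begin{proof}
Otherwise there are classes $\alpha_0,\dots,\alpha_\nu$, no two of which are equal or opposite. Replacing some by their opposites, we may assume that any two of their directions are equal or linearly independent. Number them so that $\alpha_j\not\preceq\alpha_i$ for $i<j$.

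Choose chains $\bH_j$ of length $w$ in $\alpha_j$ one at a time. By (D2), we can translate $\bH_j$ so that $\bH_j^+$ meets $\bH_i^-$ for all $i<j$. The side $\bH_i^+$ meets $\bH_j^-$ because $\alpha_j\not\preceq\alpha_i$. By (D2), both $\bH_i^+\cap\bH_j^+$ and $\bH_i^-\cap\bH_j^-$ contain points of $B_1x$. This contradicts Lemma~\ref{lem:rank}.
\end{proof}

The group $A$ acts on $\cI$. Let $A_0$ be the kernel of the action of $B$, a normal subgroup of finite index in $A$. If $b\in A_0$ and $H\in\cK$, then (D3) gives $a^NH\subseteq bH\subseteq a^{-N}H$ for some $N$. So $\Psi\circ b^{-1}-\Psi$ is bounded and $b\in B_H$. Thus (D1)--(D3) hold for all $b\in A_0$.

Let $V$ be the dual of the span of all the directions in $\Hom(A_0,\R)$. Evaluation gives a homomorphism $A_0\to V$ whose image spans $V$. Conjugation gives a linear action of the finite group $A/A_0$ on $V$, and we fix an invariant inner product. Since $H^2(A/A_0,V)=0$, the translation action of $A_0$ on $V$ extends to an affine action of $A$ with this linear part. Let $\lambda_\alpha$ be the unit functional on $V$ in the direction of $\alpha$; we also evaluate it on $A_0$. For $g\in A$ and $v\in V$,
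\begin{equation}\label{eq:cocycle}
\lambda_{g\alpha}(gv)=\lambda_\alpha(v)+\lambda_{g\alpha}(g0).
\end{equation}

\subsection{Heights}

\begin{defn}
A \emph{height} is a function $\theta\colon\cK\to\R$ such that:
\begin{itemize}
\item[(H1)] $K\subseteq H$ implies $\theta(K)\ge\theta(H)$;
\item[(H2)] $\theta(gH)=\theta(H)+\lambda_{g\alpha}(g0)$ for $g\in A$ and $H\in\alpha$;
\item[(H3)] $\theta(H^c)=-\theta(H)$.
\end{itemize}
\end{defn}

If $\theta$ satisfies (H1) and (H2), then its \emph{symmetrisation} $\frac12(\theta(H)-\theta(H^c))$ is a height. For $H\in\alpha$, the quantity $\inf\{\lambda_\alpha(g0):g\in A,\ gx\in H\}$ is finite by (D2). It satisfies (H1), and it satisfies (H2) by \eqref{eq:cocycle}. So heights exist.

The next lemma is where we gain control over infinitely many orbits of sets at once.

\begin{lem}\label{lem:staircase}
For each height $\theta$ there is $D$ with the following property. Let $\alpha\preceq\beta$, and let $\bH$ and $\bK$ be chains of length $w$ in $\alpha$ and $\beta$ respectively. If $\theta(K_1)\ge\theta(H_w)+D$, then $K_w\subseteq H_1$.
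\end{lem}

\begin{proof}
Fix $P\in\alpha$ and $P'\in\beta$ with $P'\subseteq P$. We claim that there is $D_1$ such that, for every $b\in A_0$ and every chain $\bK$ of length $w$ in $\beta$,
\[
\theta(K_1)\ge\theta(bP')+D_1\quad\Longrightarrow\quad K_w\subseteq bP'.
\]
Suppose not. By (H2), the claim then fails for each fixed $b$ and every $D_1$. We construct chains $\bK_0,\dots,\bK_\nu$ of length $w$ in $\beta$. Given the first $j$ of them, use (D3) to find $bP'$ containing all their members. Then choose $\bK_j$ with $\bK_j^+\not\subseteq bP'$, and with heights exceeding those of all earlier members. For $i<j$, the side $\bK_j^+$ meets $\bK_i^-$ by construction, and $\bK_i^+$ meets $\bK_j^-$ by (H1). The other two intersections are nonempty by (D2). This contradicts Lemma~\ref{lem:rank}.

Apply the claim also to $\bar\alpha$ and $P^c$. After enlarging $D_1$, it says that $\theta(bP)\ge\theta(H_w)+D_1$ implies $bP\subseteq H_1$. Since $\lambda_\alpha(A_0)$ is coarsely dense in $\R$, for large $D$ some $b$ meets both conditions. Then $K_w\subseteq bP'\subseteq bP\subseteq H_1$. There are only finitely many pairs $\alpha,\beta$ to consider.
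\end{proof}

Define the \emph{speed} of a class $\alpha$ by
\[
c_\alpha=\sup\big\{m/\lambda_\alpha(b):m\ge1,\ b\in A_0,\ H_0\Supset\dots\Supset H_m=bH_0\text{ in }\alpha\big\}.
\]
To see that this makes sense, fix $g\in A_0$ with $\lambda_\alpha(g)>0$. Concatenating $j$ translates of such a chain gives a chain of length $jm+1$ from $H_0$ to $b^jH_0$. By (D2), it separates two points of $\langle g\rangle x$ whose exponents differ by at most $j\max\{\lambda_\alpha(b),0\}/\lambda_\alpha(g)+O(1)$. Letting $j\to\infty$ shows that $\lambda_\alpha(b)>0$ and that $0<c_\alpha\le\sigma(x,gx)/\lambda_\alpha(g)$. Speeds are unchanged by $A$ and by taking complements.

\begin{prop}\label{prop:height}
There is a height $\theta$ such that $\theta(K)\ge\theta(H)+1/c_\alpha$ whenever $K\Subset H$ both belong to $\alpha$.
\end{prop}

\begin{proof}
Start with any height $t$, and let $D$ be given by Lemma~\ref{lem:staircase}. We first find $D_2$ such that every chain $H_1\Supset\dots\Supset H_m$ in a class $\alpha$ satisfies
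\begin{equation}\label{eq:additive}
(m-1)/c_\alpha\le t(H_m)-t(H_1)+D_2.
\end{equation}
We may assume $m\ge2w$. Choose $b\in A_0$ so that $\lambda_\alpha(b)$ exceeds $t(H_m)-t(H_1)+D$ by a bounded amount. Apply Lemma~\ref{lem:staircase} to the last $w$ terms of the chain and the $b$--translate of its first $w$ terms. This gives $bH_w\subseteq H_{m-w+1}$. So $H_w\Supset\dots\Supset H_{m-w}\Supset bH_w$, whence $m-2w+1\le c_\alpha\lambda_\alpha(b)$. This proves \eqref{eq:additive}.

Consider a finite descending sequence $K_0\supseteq\dots\supseteq K_l$ in $\cK$. Give a step weight $1/c_\alpha$ if its two terms belong to the same class $\alpha$ and are related by $\Supset$, and weight $0$ otherwise. Let $\theta_+(H)$ be the supremum of $t(K_0)$ plus the total weight, over all sequences ending at $H$. The classes of the terms increase and no two are opposite, so at most $\nu$ classes occur. Hence $t\le\theta_+\le t+\nu D_2$, by \eqref{eq:additive} and (H1).

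The function $\theta_+$ satisfies (H1), (H2) and the required inequality. Since $c_{\bar\alpha}=c_\alpha$, so does its symmetrisation.
\end{proof}

\subsection{Finding skewered sets}
Put $L=(\nu+1)w$.

\begin{lem}\label{lem:skewer}
Let $\bH$ be a chain of length $L$, and let $b\in B$ and $p\in M$. Suppose that $\bH^-\in b^lp$ for $-\nu\le l\le0$, and $\bH^+\in b^lp$ for $1\le l\le\nu+1$. Then some member of $\bH$ is skewered.
\end{lem}

\begin{proof}
For $0\le j\le\nu$, let $\bK_j=b^j(H_{(\nu-j)w+1},\dots,H_{(\nu-j+1)w})$. By Lemma~\ref{lem:rank}, there are $i<j$ such that $\bK_i$ and $\bK_j$ do not cross. The orientations $p$, $b^jp$ and $b^{\nu+1}p$ witness three of the four intersections of sides. The remaining one, $\bK_i^-\cap\bK_j^+$, is therefore empty. This means that
\[
b^{j-i}H_{(\nu-j+1)w}\subseteq H_{(\nu-i)w+1}\Subset H_{(\nu-j+1)w}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:bend}
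Let $b\in B$ and $p\in M$, and let $R$ be an integer such that $\sigma(p,\med(b^{-l}p,p,b^lp))\le R$ for all $l$. Then every chain of length at least $T(R)=L+4\nu R$ separating $p$ from $bp$ has a skewered member.
\end{lem}

\begin{proof}
Let the chain have length $m$, and let $f(l)$ be the number of its members that belong to $b^lp$. Then $f(0)=0$ and $f(1)=m$. The hypothesis also holds at $b^lp$, so for all $l,j$,
\[
\min\{f(l-j),f(l+j)\}-R\le f(l)\le\max\{f(l-j),f(l+j)\}+R.
\]
Thus $f(2j)\ge f(j)-R$ whenever $f(j)>R$, and $f(2j+1)\ge\min\{f(2j),f(2j+2)\}-R$. By induction, $f(l)\ge m-2(l-1)R$ for $1\le l\le\nu+1$. Symmetrically, $f(l)\le2\nu R$ for $-\nu\le l\le0$. Discard $2\nu R$ members from each end of the chain and apply Lemma~\ref{lem:skewer}.
\end{proof}

\begin{defn}
A set is \emph{deep} if it contains a skewered set. We call $H$ \emph{essential} if both $H$ and $H^c$ are deep, \emph{dominant} if only $H$ is deep, and \emph{shallow} if neither is. Let $\cD$ and $\cS$ be the families of dominant and shallow sets.
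\end{defn}

These families are $A$--invariant, and skewered sets are essential. A set disjoint from a deep set has deep complement. Therefore a dominant set meets every deep set and every shallow set, and a shallow set meets every deep set. It also follows that no chain contains both a shallow set and an essential set.

\begin{lem}\label{lem:essential}
In a chain of essential sets, all but at most $(\nu+1)L$ members are skewered. The skewered members form at most $\nu$ blocks of consecutive terms, each in a single class, and the classes increase along the chain.
\end{lem}

\begin{proof}
Any $L$ consecutive members lie between two nested skewered sets, which have a common direction $\lambda$. Take $g\in A_0$ with $\lambda(g)>0$. By (D2), Lemma~\ref{lem:skewer} applies with $p=g^{-N}x$ and $b=g^{2N}$ for large $N$. So one of the $L$ members is skewered. The classes of the skewered members increase and no two are opposite, so there are at most $\nu$ of them. Each occupies a block, since a set between two members of a class lies in that class.
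\end{proof}

\section{The flat torus theorem}\label{sec:main}

We now state the main theorem in full. For a subgroup $\Gamma\le G$, define its \emph{coarse minsets} by
\[
\Min_R(\Gamma)=\{p\in M:\sigma(p,\med(g^{-1}p,p,gp))\le R\text{ for all }g\in\Gamma\}.
\]
Products carry the maximum metric and the product median.

\begin{thm}\label{thm:main}
Let $X$, $G$ and $M$ be as in Section~\ref{sec:model}. There is a uniform $C$ such that the following holds. Let $A\le G$ be virtually abelian. Suppose that $A$ has a balanced abelian subgroup of finite index, or that $A$ is finitely generated and all its elements are median-semisimple. Then there exist:
\begin{itemize}
\item a finite-index abelian subgroup $A_0\unlhd A$;
\item a Helly graph $Y$ with a median, on which $A$ acts with bounded orbits;
\item an isometric action of $A$ on $E=\ell^\infty_k$, for some $k\le\nu$, in which $A_0$ acts by translations;
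\item an $A$--invariant convex polyhedral cone $\Omega\subseteq E$ that has nonempty interior and is closed under medians;
\item a map $\phi\colon Y\times\Omega\to M$;
\end{itemize}
with the following properties.
\begin{enumerate}
\item\label{it:embedding} The map $\phi$ is a $C$--equivariant, $C$--quasimedian $(1,C)$--quasi-isometric embedding.
\item\label{it:subspaces} There are $A$--invariant linear subspaces $F\subseteq E'$ of $E$, contained in $\Omega$, such that $A_0$ acts cocompactly on $F$, and $E'$ is a median subalgebra isometrically isomorphic to some $\ell^\infty_{k'}$.
\item\label{it:convex} Each $\phi(\{y\}\times\Omega)$ is at finite Hausdorff distance from a convex subset of $M$.
\item\label{it:minset} The sets $Y^A\subseteq Y^{A_0}$ of Lemma~\ref{lem:fix} are nonempty, coarsely injective median subalgebras. For every $R\ge C$, the set $\Min_R(A_0)$ contains $\phi(Y^{A_0}\times\Omega)$ and lies in a bounded neighbourhood of it.
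\end{enumerate}
\end{thm}

\begin{proof}
Under either hypothesis, we can choose $B\unlhd A$ abelian of finite index, a balanced set $S\subseteq B$ closed under taking powers, and an integer $n$, so that every element of $B$ is a product of at most $n$ elements of $S$. Indeed, take $S=B$ in the first case and a finite union of cyclic subgroups in the second. We use the notation of Section~\ref{sec:skewered}, with $\theta$ as in Proposition~\ref{prop:height}.

Since $B$ is abelian, the hypothesis of Lemma~\ref{lem:bend} holds with a single $R$ for all $b\in S$ and $p\in Bx$. Join two points of $Bx$ by at most $n$ steps in $S$. Each member of a chain separating them is entered during some step. So:
\begin{itemize}
\item[($*$)] chains that separate two points of $Bx$ and have no skewered member are of bounded length.
\end{itemize}

\medskip\noindent\textbf{The factors, and proof of \eqref{it:subspaces}.}
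Let $Y=M(\cS)$. By ($*$), $A$ has bounded orbits in $Y$. Define
\begin{align*}
E&=\{u\in\R^{\cI}:u_{\bar\alpha}=-u_\alpha\text{ for all }\alpha\},\\
\Omega&=\{u\in E:u_\alpha/c_\alpha\ge u_\beta/c_\beta\text{ whenever }\alpha\preceq\beta\}.
\end{align*}
With the supremum norm, $E\cong\ell^\infty_k$, and $k\le\nu$ by Lemma~\ref{lem:classes}. The cone $\Omega$ is closed under medians. Setting $u_\alpha/c_\alpha=|\{\beta:\beta\succ\alpha\}|-|\{\beta:\beta\prec\alpha\}|$ gives an interior point.

Define $\iota\colon V\to E$ by $\iota(v)_\alpha=c_\alpha\lambda_\alpha(v)$, and let $F=\iota(V)$. Let $A$ act on $E$ by
\[
(gu)_{g\alpha}=u_\alpha+c_\alpha\lambda_{g\alpha}(g0).
\]
By \eqref{eq:cocycle}, this is an isometric action and $\iota$ is equivariant. It preserves $\Omega$, since comparable classes have the same direction. The group $A_0$ acts by translations whose vectors span $F$, so it acts cocompactly on $F$.

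Let $E'$ be the subspace on which $u_\alpha/c_\alpha=u_\beta/c_\beta$ whenever $\lambda_\alpha=\lambda_\beta$. It is an invariant median subalgebra with $F\subseteq E'\subseteq\Omega$. From each pair of opposite directions, choose a class of greatest speed. The corresponding coordinates identify $E'$ with some $\ell^\infty_{k'}$.

\medskip\noindent\textbf{Construction of $\phi$.}
For $u\in\Omega$, let
\[
\cK(u)=\bigcup_{\alpha\in\cI}\{H\in\alpha:\theta(H)<u_\alpha/c_\alpha\}.
\]
This family is linked. For suppose that $H\in\alpha$ and $K\in\beta$ are disjoint members of it. Then $K\subseteq H^c$, so $\bar\alpha\preceq\beta$ and
\[
-\theta(H)\le\theta(K)<u_\beta/c_\beta\le-u_\alpha/c_\alpha,
\]
which contradicts $H\in\cK(u)$. By the remarks before Lemma~\ref{lem:essential}, $\cD\cup y\cup\cK(u)$ is linked for each $y\in Y$. Call an orientation of all nonempty proper subsets \emph{adapted} to $(y,u)$ if it contains this family. Let $\phi(y,u)$ be any adapted orientation. We check below that it lies in $M$.

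\medskip\noindent\textbf{Upper bound.}
Let $p$ and $p'$ be adapted to $(y,u)$ and $(y',u')$. We claim that
\begin{equation}\label{eq:upper}
\sigma(p,p')\le\max\{\sigma_Y(y,y'),\|u-u'\|\}+C_1,\qquad C_1=(\nu+1)L+\nu.
\end{equation}
A chain separating $p$ from $p'$ contains no dominant set and no complement of one. So its members are all shallow or all essential. In the first case, its length is at most $\sigma_Y(y,y')$.

In the second case, apply Lemma~\ref{lem:essential}. Suppose there are skewered members, and let their classes be $\alpha_1\prec\dots\prec\alpha_r$. Let $\theta_-$ and $\theta_+$ be their least and greatest heights, and let $\alpha$ be the fastest of the $\alpha_i$. By Proposition~\ref{prop:height}, there are at most $c_\alpha(\theta_+-\theta_-)+\nu$ skewered members. The first of them is not in $p$, and the last is in $p'$. Therefore
\[
\frac{u_\alpha}{c_\alpha}\le\frac{u_{\alpha_1}}{c_{\alpha_1}}\le\theta_-\qquad\text{and}\qquad\theta_+\le\frac{u'_{\alpha_r}}{c_{\alpha_r}}\le\frac{u'_\alpha}{c_\alpha}.
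\]
So $c_\alpha(\theta_+-\theta_-)\le u'_\alpha-u_\alpha$, which proves \eqref{eq:upper}.

\medskip\noindent\textbf{Finite distance, and proof of \eqref{it:convex}.}
For $p\in M$, let $\delta(p)$ be the supremum of the lengths of chains of dominant sets not belonging to $p$. We find $D_3$, independent of $p$, and a point $\pi(p)\in\Omega$ such that
\begin{equation}\label{eq:project}
\sigma(p,p')\le\delta(p)+D_3\quad\text{for every }p'\text{ adapted to }(p\cap\cS,\pi(p)).
\end{equation}

Let $s_\alpha$ be the supremum of $\theta(H_1)$ over chains $\bH$ of length $w$ in $\alpha$ with $H_w\in p$. Such chains exist by (D2). Let $D$ be given by Lemma~\ref{lem:staircase}. Suppose $\alpha\preceq\beta$, and let $\bH$ and $\bK$ be chains of length $w$ in $\alpha$ and $\beta$ with $H_1\notin p$ and $K_w\in p$. Then $K_w\not\subseteq H_1$, so $\theta(K_1)<\theta(H_w)+D$. Taking suprema gives $s_\beta+s_{\bar\alpha}\le D$. In particular, each $s_\alpha$ is finite.

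Put $s^+_\alpha=\max_{\beta\succeq\alpha}s_\beta$, so that $s^+_\alpha+s^+_{\bar\alpha}\le D$. Define $\pi(p)=u$ by $u_\alpha/c_\alpha=\frac12(s^+_\alpha-s^+_{\bar\alpha})$. Then $u\in\Omega$ and $u_\alpha/c_\alpha\ge s_\alpha-D/2$.

Now take a chain whose members lie in $p\smallsetminus p'$. None of them is shallow or dominant, and at most $\delta(p)$ have dominant complement. The members in a class $\alpha$ have height at least $s_\alpha-D/2$, and all but the last $w-1$ of them have height at most $s_\alpha$. So there are at most $c_\alpha D/2+w$ of them. With Lemma~\ref{lem:essential}, this proves \eqref{eq:project}.

By (D2), every dominant set contains a point of $Bx$. Dominant sets are not skewered, so ($*$) gives $\delta(x)<\infty$. By \eqref{eq:project} and \eqref{eq:upper}, every adapted orientation therefore lies in $M$. The set $\{p\in M:\cD\cup y\subseteq p\}$ is convex and contains $\phi(\{y\}\times\Omega)$. By \eqref{eq:project}, it lies in the $D_3$--neighbourhood of that set. This proves \eqref{it:convex}.

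\medskip\noindent\textbf{Lower bound.}
Clearly $\sigma(\phi(y,u),\phi(y',u'))\ge\sigma_Y(y,y')$. Suppose $r=\|u-u'\|>0$, and choose $\alpha$ with $u'_\alpha-u_\alpha=r$. Write $h=c_\alpha\theta$ on $\alpha$. Fix $b\in A_0$ with $\ell=c_\alpha\lambda_\alpha(b)>r$, and fix $0<\epsilon<1/\ell$.

By the definition of $c_\alpha$, there is a periodic bi-infinite chain $(H_i)$ in $\alpha$ along which $h$ increases by at most $1+\epsilon$ per step on average. The intervals $[h(H_i),h(H_i)+1)$ are disjoint by Proposition~\ref{prop:height}. So the part of $\R$ that they leave uncovered has density at most $\epsilon$. Hence, for some $j$, the uncovered part of $(u_\alpha,u_\alpha+\ell)+j\ell$ has measure less than $1$. Translating the chain by $b^{-j}$, we may take $j=0$. Then at least $r-2$ of the values $h(H_i)$ lie in $(u_\alpha,u'_\alpha)$. The corresponding sets separate $\phi(y,u)$ from $\phi(y',u')$. Thus
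\[
\sigma(\phi(y,u),\phi(y',u'))\ge\max\{\sigma_Y(y,y'),\|u-u'\|-2\}.
\]

\medskip\noindent\textbf{Proof of \eqref{it:embedding} and \eqref{it:minset}.}
By \eqref{eq:upper}, two orientations adapted to the same pair are $C_1$--close. By (H2), $g\phi(y,u)$ is adapted to $(gy,gu)$. The median of orientations adapted to three pairs is adapted to the median of those pairs. Together with the two distance bounds, this proves \eqref{it:embedding}.

The first statement in \eqref{it:minset} is Lemma~\ref{lem:fix}. Since $A_0$ acts on $E$ by translations, \eqref{it:embedding} gives $\phi(Y^{A_0}\times\Omega)\subseteq\Min_C(A_0)$ after a uniform enlargement of $C$. Conversely, let $p\in\Min_R(A_0)$, where we may take $R$ to be an integer. By Lemma~\ref{lem:bend}, the $A_0$--orbit of $p\cap\cS$ in $Y$ has diameter less than $T(R)$. Every dominant set belongs to $bp$ for some $b\in A_0$, so the same lemma gives $\delta(p)<T(R)$. By \eqref{eq:project}, Lemma~\ref{lem:fix} and \eqref{eq:upper}, the point $p$ is within $3T(R)+D_3+C_1$ of $\phi(Y^{A_0}\times\Omega)$.
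\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Assume \eqref{it:bal}, or assume that $A$ is finitely generated and satisfies \eqref{it:elements}. Apply Theorem~\ref{thm:main} with $G=A$, and choose $y\in Y^A$. Composing $\phi(y,\cdot)|_{E'}$ with a nearest-point map $M\to X$ gives \eqref{it:flat}. Segments in $F$ are monotone in each coordinate, so their images are quasimedian quasigeodesics of uniform quality. If $A$ is virtually $\Z^n$ and acts properly on $X$, then it acts properly and cocompactly on $F$, so $\dim F=n$.

Conversely, assume \eqref{it:flat}. Isometries of $\ell^\infty_k$ are affine, with linear part a signed permutation. So a finite-index abelian subgroup of $A$ acts by translations, and it is balanced because $\med(-v,0,v)=0$. Finally, \eqref{it:bal} implies \eqref{it:elements}: by (C1), an element is median-semisimple as soon as some nonzero power of it is.
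\end{proof}

\begin{remark}[Hierarchically hyperbolic spaces]\label{rem:HHS}
An HHS is a coarse median space of finite rank, with parameters controlled by the HHS parameters, and its hierarchy paths are the quasimedian quasigeodesics \cite{BHS}, \cite[Sec.~2 and App.~A]{AH}. Suppose that $A$ acts hierarchically semisimply, and let $g\in A$ have unbounded orbits. A power of $g$ is loxodromic on some domain \cite[Lem.~5.2]{AH}. So $\langle g\rangle$ acts properly, and the cyclic case of \cite[Thm.~6.1]{AH} shows that its orbits follow hierarchy paths. Thus $g$ is median-semisimple, and the hypotheses of \cite[Thm.~1.3]{AH} imply ours.

To recover the exact equivariance in their statement, use the invariant set $A\phi(F)$. Send each of its points $z$ to the Euclidean circumcentre of the uniformly bounded set $\{gv:g\in A,\ v\in F,\ g\phi(v)=z\}$. This is an equivariant quasi-isometry to $F$ with uniform constants.

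Similarly, the $A$--invariant translates of $F$ in $\Omega$ form a product $\Omega_0\times F$, where $\Omega_0$ is a Euclidean polyhedral cone on which $A$ acts trivially. Restricting $\phi$ to $Y^A\times\Omega_0\times F$ gives a product of the shape found in \cite[Thm.~6.1(3)]{AH}.
\end{remark}

\section{Applications}\label{sec:applications}

In this section, $G$ acts geometrically by automorphisms on $X$, and hence geometrically on $M$. Fix $x\in X$.

\subsection{Semisimplicity in geometric actions}
We straighten an orbit by taking a weighted majority vote among its points.

\begin{lem}\label{lem:vote}
Let $g\in G$ and $D=\sigma(x,gx)$. For each $N$ there is $p\in M$ such that $\sigma(p,gp)\le2D$ and $\sigma(p,\med(g^{-l}p,p,g^lp))\le D$ for $1\le l\le N$.
\end{lem}

\begin{proof}
Choose $q\in(0,1)$ with $N^2(q^{-1}-1)<q^{2N}$. Put $\varepsilon_H(j)=1$ if $g^jx\in H$, and $\varepsilon_H(j)=-1$ otherwise. Define
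\[
W_H(s)=\sum_{j\in\Z}q^{|j-s|}\varepsilon_H(j).
\]
The sets with $W_H(0)>0$ form a linked family; let $p$ be an orientation containing it. Then $H\in g^sp$ implies $W_H(s)\ge0$, and $H\notin g^sp$ implies $W_H(s)\le0$. If a chain of length $m$ separates $x$ from $p$, then $g^jx\notin H_m$ whenever $|j|D<m$. As $W_{H_m}(0)\ge0$, this bounds $m$. So $p\in M$.

Let $\bH$ be a chain of length $D+1$ with $W_{H_1}(0)\le0$ and $W_{H_{D+1}}(s)\ge0$ for some $s$. Then $\langle g\rangle x$ meets both sides of $\bH$. Let $P=\{j:g^jx\in H_1\smallsetminus H_{D+1}\}$. The chain cannot separate consecutive points of the orbit. So $P$ contains $j$ or $j+1$ whenever $\varepsilon_{H_1}(j)\ne\varepsilon_{H_1}(j+1)$, and in particular $P\ne\emptyset$. Put $\omega(s)=\sum_{j\in P}q^{|j-s|}$. For all $s$,
\begin{equation}\label{eq:band}
W_{H_1}(s)-W_{H_{D+1}}(s)=2\omega(s)>0.
\end{equation}

Suppose that a chain of length $2D+1$ separates $p$ from $gp$. Since $g^{j+1}x\in H_{2D+1}$ implies $g^jx\in H_{D+1}$, we get $W_{H_{D+1}}(0)\ge W_{H_{2D+1}}(1)\ge0\ge W_{H_1}(0)$. This contradicts \eqref{eq:band}, so $\sigma(p,gp)\le2D$.

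Now suppose that a chain of length $D+1$ separates $p$ from $\med(g^{-l}p,p,g^lp)$, where $1\le l\le N$. It then separates $p$ from both $g^{\pm l}p$. Write $W=W_{H_1}$ and $\varepsilon=\varepsilon_{H_1}$. We have $W(0)\le0$, and \eqref{eq:band} gives $W(\pm l)\ge2\omega(\pm l)\ge2q^N\omega(0)$. On the other hand, summation by parts gives
\[
W(s+1)-2W(s)+W(s-1)=\sum_j\big(q^{|j-s|}-q^{|j+1-s|}\big)\big(\varepsilon(j+1)-\varepsilon(j)\big).
\]
Each nonzero term has $j\in P$ or $j+1\in P$, so the sum is at most $4(q^{-1}-1)\omega(s)$. Adding these inequalities for $|s|<l$, with weights $l-|s|$, yields
\[
4q^N\omega(0)\le W(l)-2W(0)+W(-l)\le4N^2(q^{-1}-1)q^{-N}\omega(0).
\]
This contradicts the choice of $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semisimple}]
Let $p_N$ be given by Lemma~\ref{lem:vote}. By coboundedness, there are $r$ and elements $h_N\in G$ with $\sigma(p_N,h_Nx)\le r$. The conjugates $h_N^{-1}gh_N$ move $x$ by at most $2D+2r$. By properness, infinitely many of them equal a single element $g'$. Theorem~\ref{thm:model}\eqref{it:lip} then gives $\sigma(x,\med(g'^{-l}x,x,g'^lx))\le D+2r$ for every $l$. So $g'$ is median-semisimple, and hence so is its conjugate $g$.
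\end{proof}

\subsection{Ascending chains}

\begin{proof}[Proof of Corollary~\ref{cor:groups}\eqref{it:acc}]
It suffices to show that an ascending chain $A_1\le A_2\le\cdots$ of finitely generated virtually abelian subgroups stabilises. By Theorem~\ref{thm:semisimple}, Theorem~\ref{thm:main} applies to each $A_j$. It gives a flat $F_j$, on which $A_j$ acts properly and cocompactly, and a coarsely equivariant map $\phi_j\colon F_j\to M$ with uniform, purely additive errors. The ranks of the $A_j$ are at most $\nu$, so we may assume they are all equal.

Let $\Gamma\le A_1$ be free abelian of finite index, with basis $b_1,\dots,b_n$. It has finite index in each $A_j$. Each $b_i$ commutes with a cocompact group of translations of $F_j$, so it acts on $F_j$ as a translation. The length of this translation is $\lim_l\sigma(x,b_i^lx)/l\le\sigma(x,b_ix)$. Hence $\Gamma0$ is $r$--dense in $F_j$, where $r=\sum_i\sigma(x,b_ix)$ does not depend on $j$.

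Every coset $\Gamma g$ in $A_j$ therefore contains an element that moves $\phi_j(0)$ by at most $r$ plus a uniform constant. Since $G$ acts geometrically, the number of such elements is bounded independently of $j$. So $[A_j:\Gamma]$ is bounded, and the chain stabilises.
\end{proof}

\subsection{Highest virtually abelian subgroups}

\begin{proof}[Proof of Corollary~\ref{cor:groups}\eqref{it:highest}]
Let $A$ be highest and virtually $\Z^n$. We use the notation of Theorem~\ref{thm:main} and its proof. Fix $y\in Y$, and let $Z$ be the centraliser of $A_0$ in $G$. We will show that $\Omega=F$.

Let $b_1,\dots,b_m$ generate $A_0$. They move the points of $\phi(\{y\}\times\Omega)$ by a bounded amount. As $hx$ ranges over orbit points near this set, the tuple $(h^{-1}b_ih)_i$ therefore takes finitely many values. Two elements $h,h'$ giving the same value satisfy $h'h^{-1}\in Z$. Hence $\phi(\{y\}\times\Omega)$ lies in a bounded neighbourhood of $Zx$.

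Choose one class $\alpha$ from each opposite pair. In it choose a set $H_\alpha$, skewered by some $a_\alpha\in A_0$, and let $\Psi_\alpha$ be the associated function. Define a Lipschitz map $\Theta\colon M\to E$ by
\[
\Theta(p)_\alpha=c_\alpha\lambda_\alpha(a_\alpha)\Psi_\alpha(p).
\]
By the definition of $\cK(u)$, the difference $\Theta(\phi(y,u))-u$ is bounded on $\Omega$. By Lemma~\ref{lem:qm}, the map $z\mapsto\Theta(zx)$ is a quasimorphism on a finite-index subgroup $Z'\le Z$. Let $\psi\colon Z'\to E$ be its homogenisation. Then $\Omega$ lies in a bounded neighbourhood of $\psi(Z')$, while $\psi(A_0\cap Z')\subseteq F$.

Suppose that $\Omega\ne F$. The cone $\Omega$ then contains points arbitrarily far from $F$, so $\psi(z)\notin F$ for some $z\in Z'$. No nonzero power of $z$ lies in $A_0$. So $\langle A_0,z\rangle$ is abelian of rank $n+1$, contradicting that $A$ is highest.

Thus $\Omega=F$, and $A$ acts cocompactly on $\Omega$. By Theorem~\ref{thm:main}\eqref{it:convex}, its orbits are at finite Hausdorff distance from a convex subset of $M$, so they are quasiconvex in $X$. Since $\Omega$ has nonempty interior, $F=E$. Hence $A$ acts properly and cocompactly on $\ell^\infty_n$, and its point group acts by signed permutations.
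\end{proof}

\end{document}
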